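# Minimax Kullback–Leibler estimation on every convex class of densities

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to universal constants, the minimax Kullback–Leibler (KL) risk of every convex class of densities, both in expectation and with high probability. No assumption is made on dimension, supports or likelihood ratios. The expected risk solves a Le Cam equation for the KL covering numbers of Hellinger balls. Confidence $1-\delta$ adds one term: the largest KL radius of a Hellinger ball of squared radius $\log(1/\delta)/n$.

We also solve the open problem of Compton, Lugosi, Mourtada, Qian and Zhivotovskiy on misspecified aggregation. The optimal rates of model aggregation and convex aggregation are unchanged under arbitrary misspecification, and the convex rate is attained by a single concave maximization.

## 1. Introduction

Densities are taken with respect to a σ-finite measure $\mu$ on a countably generated measurable space $\mathcal X$. Write
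$$K(p,q)=\int p\log\frac pq,\qquad h^2(p,q)=\int(\sqrt p-\sqrt q)^2 .$$
Both functions are jointly convex, $h$ is a metric, and $h^2\le K$. The letter $C$ and the symbols $\lesssim,\asymp$ refer to universal constants. Throughout, $0<\delta\le 1/4$ and $\ell=\log(1/\delta)$.

Let $\mathcal P$ be a class of densities, and let $P^n$ be the law of $n$ i.i.d. observations from $p$. The minimax risk and the minimax quantile are
$$R_n=\inf_{\hat p}\sup_{p\in\mathcal P}\mathbb E_{P^n}K(p,\hat p),\qquad
R_{n,\delta}=\inf\Big\{r:\ \exists\hat p,\ \sup_{p\in\mathcal P}P^n\big(K(p,\hat p)>r\big)\le\delta\Big\}.$$
Estimators may output any density.

For a set $A$ of densities, let $N(A,\varepsilon)$ be the least number of KL balls $\{p:K(p,q)\le\varepsilon\}$, with arbitrary centres $q$, that cover $A$. Let $\operatorname{rad}(A)=\inf_q\sup_{p\in A}K(p,q)$. In particular $R_0=\operatorname{rad}(\mathcal P)$.

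### Previous results

Le Cam [9] and Birgé [2] bounded the Hellinger risk by local Hellinger entropy. For KL loss, Yang and Barron [14] proved
$$R_n\le\inf_\varepsilon\{\varepsilon+n^{-1}\log N(\mathcal P,\varepsilon)\}.$$
They showed that this is tight for sufficiently rich classes on which KL is comparable to a squared metric. On parametric classes it loses a factor $\log n$.

Shrotriya and Neykov [12] characterized $R_n$ by local entropy for convex classes whose densities are bounded above and below, with constants depending on those bounds. Jia, Polyanskiy and Wu [8] treated Gaussian mixtures by proving that $K$ and $h^2$ are comparable there. Bilodeau, Foster and Roy [1] obtained entropy characterizations up to logarithmic factors.

Without comparability of $K$ and $h^2$, even finite alphabets were settled only recently. Mourtada [11] showed that on $M$ letters the minimax quantile has order $(M+\ell\log M)/n$; see also [7]. Compton, Lugosi, Mourtada, Qian and Zhivotovskiy [5] extended this upper bound to the convex hull of any $M$ densities. They also proved the bound $\ell\log M/n$ for a class of $M$ densities.

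When the true density is arbitrary, the excess risk bounds in [5, Section 7] are
$$\frac{\ell\log(nM)}n\quad\text{(model aggregation)},\qquad \frac{M\log^2(nM)+\ell\log(nM)}n\quad\text{(convex aggregation)}.$$
The optimal rates are stated there as an open question.

### New results

Define
$$B(p,t)=\{p'\in\mathcal P:h^2(p,p')\le t\},\qquad D(\varepsilon)=\sup_{p\in\mathcal P}\log N\big(B(p,9\varepsilon),\varepsilon\big),$$
$$\varepsilon_n=\inf\{\varepsilon>0:D(\varepsilon)\le n\varepsilon\},\qquad \omega(t)=\sup_{p\in\mathcal P}\operatorname{rad}B(p,t).$$

**Theorem 1.** *For every nonempty convex class of densities, every $n\ge1$ and every $\delta\le1/4$,*
$$R_n\asymp\varepsilon_n,\qquad R_{n,\delta}\asymp\varepsilon_n+\omega\Big(\frac{\log(1/\delta)}n\Big).$$
*The constants are universal, and infinite values are allowed.*

For the convex hull of $M\ge2$ densities, the covering results of [5] give $D(\varepsilon)\lesssim M$ and $\omega(t)\lesssim t\log M$. Theorem 1 thus explains both terms of their rate. It also gives matching bounds for each individual dictionary, finite or infinite.

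A consequence is that the deviation term found in [11] for Laplace's estimator suffices on all convex classes.

**Corollary 2.** *For every convex class, $R_{n,\delta}\lesssim R_n+\ell\log(e\ell)/n$.*

Theorem 1 is a property of KL loss: its analogue for Hellinger loss is false. Let $r_j$ be the Rademacher functions, and consider the convex hull of the laws with density $(1-\gamma)(1+r_j/2)$ on $[0,1)$ and an atom of mass $\gamma\le1/2$ at $j=1,2,\dots$. This class contains an infinite set with constant Hellinger separation. By the argument of Lemma 11, its local Hellinger entropy is infinite at all scales below a constant. Yet estimating the mixing weights from the observed atoms gives squared Hellinger risk $O(\gamma+1/(n\gamma))$.

For the misspecified problem, let $p_1,\dots,p_M$ be arbitrary densities, $M\ge2$. Let $\Delta\subset\mathbb R^M$ be the probability simplex, and put $p_\theta=\sum_j\theta_jp_j$. The sample comes from an arbitrary density $p^\star$.

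**Theorem 3.** *Let $\lambda\ge1$, and let $\hat\theta$ maximize*
$$\sum_{i=1}^n\log p_\theta(X_i)+\lambda\sum_{j=1}^M\log\theta_j$$
*over $\Delta$. With probability at least $1-\delta$,*
$$K(p^\star,p_{\hat\theta})\le\min_{\theta\in\Delta}K(p^\star,p_\theta)+C\,\frac{\lambda M+\ell\log(M+\ell/\lambda)}n .$$
*In particular, $\lambda=1+\ell/M$ gives excess risk $C(M+\ell\log M)/n$, and $\lambda=1$ gives expected excess risk $CM/n$.*

On a finite alphabet this is the add-$\lambda$ estimator, and the choice of $\lambda$ follows [11].

**Theorem 4.** *Write $\|\theta\|_0$ for the number of nonzero coordinates of $\theta$. There is an estimator such that, for every $p^\star$, with probability at least $1-\delta$,*
$$K(p^\star,\hat p)\le\min_{\theta\in\Delta}\Big\{K(p^\star,p_\theta)+C\,\frac{\|\theta\|_0\log(eM/\|\theta\|_0)+\ell\log M}n\Big\}.$$
*In particular, $K(p^\star,\hat p)\le\min_jK(p^\star,p_j)+C\ell\log M/n$.*

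The model and convex aggregation rates match the well-specified lower bounds of [7, 11]. These hold for $\ell<n$, with $M\le n$ in the convex case; see [5, Section 1.1]. This answers the open question of [5].

### Method

The main new tool for Theorem 1 is a superposition inequality (Lemma 8). It says that on a convex class, the parts of a density that exceed the prior mean by a factor $k$ can be learned from only $n/k$ observations. This replaces the usual assumption of bounded likelihood ratios.

The estimators in Theorem 1 come from a minimax theorem and are not explicit. Theorems 3 and 4 use explicit estimators and are proved independently of Theorem 1.

## 2. Preliminaries

We use three known results.

**(YB)** ([3, 14].) Let $q_j$ be countably many densities, with weights $w_j>0$ satisfying $\sum w_j\le1$. For $n\ge0$, the progressive mixture estimator satisfies, for every density $p$,
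$$\mathbb EK(p,\hat p)\le\inf_j\Big\{K(p,q_j)+\frac{\log(1/w_j)}{n+1}\Big\}.$$

**(Agg)** ([13]; [5, Lemma 2].) Suppose the densities $q_1,\dots,q_m$ satisfy $q_j\le bq_k$ for all $j,k$, where $b\ge e$. There is an estimator with values in their convex hull such that, for every density $p$ and every $x>0$, with probability at least $1-e^{-x}$,
$$K(p,\hat p)\le\min_jK(p,q_j)+\frac{2\log m+9x\log b}n .$$

**(Test)** ([2, 9].) Between two convex sets of densities at $h$-distance at least $d$, there is a test whose two error probabilities are uniformly at most $e^{-nd^2/2}$.

All priors below have finite support. If $p$ is random with mean $\bar p$, then
$$\mathbb EK(p,q)=\mathbb EK(p,\bar p)+K(\bar p,q).\tag{1}$$
So the posterior mean is the Bayes estimator, and additional information cannot increase the Bayes risk.

For a function $f\ge0$, put
$$S(p,f)=\int p\log_+(p/f).$$
This is increasing in $p$, and decreasing and convex in $f$.

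**Lemma 5.** *Let $p,q,g$ be densities and let $\kappa\ge e$.*

*(a) $S(p,eq)\le K(p,q)\le S(p,\kappa q)+8(\log\kappa)\,h^2(p,q)$.*

*(b) Put $m=\int(q-\kappa g)_+$ and $q^\sharp=\frac12\min(q,\kappa g)+\frac12(1+m)g$. Then $q^\sharp$ is a density, $g/2\le q^\sharp\le\kappa g$, and*
$$h^2(q^\sharp,g)\lesssim h^2(q,g),\qquad K(p,q^\sharp)\lesssim K(p,q)+S(p,\kappa g)+h^2(p,g).$$

*Proof.* (a) We may assume $p\ll q$. Then $K(p,q)=\int q\,\varphi(p/q)$, where $\varphi(u)=u\log u-u+1\ge u\log_+(u/e)$. For $u\le e$ we have $\varphi(u)\le(u-1)^2\le8(\sqrt u-1)^2$. For $u>e$ we have $\varphi(u)\le u\log_+(u/\kappa)+u\log\kappa$ and $u\le7(\sqrt u-1)^2$.

(b) The last inequality gives $m\le7h^2(q,g)$. By convexity, $h^2(q^\sharp,g)\le\frac12h^2(q,g)+\frac m2$. Consequently $h^2(p,q^\sharp)\lesssim K(p,q)+h^2(p,g)$. Also
$$S(p,2eq^\sharp)\le S(p,eq)+S(p,\kappa g).$$
Now apply (a). ∎

The next lemma is a version of the redundancy–capacity theorem; compare [6].

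**Lemma 6.** *Let $(p_\theta,Q_\theta)_{\theta\in\Theta}$ be any family in which $p_\theta$ is a density and the $Q_\theta$ are laws of an observation $W$, dominated by a probability measure $\nu$. Then*
$$\inf_{\hat p}\sup_\theta\mathbb E_{Q_\theta}K(p_\theta,\hat p(W))=\sup_{\text{finite priors}}\mathbb EK\big(p_\theta,\mathbb E[p_\theta\mid W]\big).$$

*Proof.* Only "$\le$" needs proof. Fix $v$ larger than the right side. Let $U$ be the set of $u\ge0$ in $L^2(\nu\otimes\mu)$ with $\int u(w,\cdot)^2d\mu\le1$ for almost every $w$. It is convex, closed and bounded, so it is weakly compact. Put
$$F_\theta(u)=\mathbb E_{Q_\theta}\int p_\theta\log\frac{p_\theta}{u(W,\cdot)^2}\in[0,\infty].$$
This functional is convex. It is lower semicontinuous in norm, by lower semicontinuity of KL and Fatou's lemma. Hence the sets $\{F_\theta\le v\}$ are weakly closed.

Fix a finite $\Theta_0\subset\Theta$. The vectors in $\mathbb R^{\Theta_0}$ that dominate $(F_\theta(u))_\theta$ for some $u\in U$ form a nonempty, convex, upward closed set. If it omitted $(v,\dots,v)$, separation would give a prior under which all its vectors have mean at least $v$. But the posterior mean, mixed with a small amount of the average of $(p_\theta)_{\theta\in\Theta_0}$, has finite risks and Bayes risk below $v$. This is a contradiction.

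So the sets $\{F_\theta\le v\}$ have the finite intersection property, and they share a point $u$. Complete $u(w,\cdot)^2$ to a density by adding mass. ∎

From here through Section 6, $\mathcal P$ is convex. Then every $B(p,t)$ is convex.

**Lemma 7.** *Let $t>0$.*

*(a) $\min(t,R_0)\le4\omega(t)$.*

*(b) For each $p_0\in\mathcal P$ there is a density $q$ such that, for all $p\in\mathcal P$,*
$$K(p,q)\lesssim L\,\omega(t)+Lt\log(eL),\qquad L=\max\{1,h^2(p,p_0)/t\}.$$

*(c) $\omega(4t)\lesssim\omega(t)$. If $\omega(t)<\infty$, then $R_0<\infty$.*

*Proof.* (a) If $B(p,t)=\mathcal P$, then $\omega(t)=R_0$. Otherwise, by convexity, some $p'\in\mathcal P$ has $h^2(p,p')=t$. Then $\max\{K(p,q),K(p',q)\}\ge t/4$ for every $q$.

(b) We use the shrinking argument of [5, Section 6.1]. Choose $q$ with $K(\cdot,q)\le\omega(t)+t$ on $B(p_0,t)$. The density $p'=p_0+(p-p_0)/L$ belongs to this ball, and $p\le Lp'$. Therefore
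$$S(p,eLq)\le L\,S(p',eq)\le L(\omega(t)+t).$$
Also $h^2(p,q)\le2Lt+2(\omega(t)+t)$. Apply Lemma 5(a) with $\kappa=eL$.

(c) By (b) and (a), $\omega(4t)\lesssim\min\{\omega(t)+t,R_0\}\lesssim\omega(t)$. The last claim follows from (b), since $h^2\le2$. ∎

## 3. The superposition inequality

**Lemma 8.** *Draw $p$ from a finite prior on $\mathcal P$ with mean $\bar p$, and let $k\ge1$ be an integer. Let $Y$ be an i.i.d. sample from $p$ of independent random size $\tau\sim\operatorname{Bin}(n,1/k)$. Put*
$$g=\tfrac1k\,\mathbb E[p\mid Y]+\big(1-\tfrac1k\big)\bar p .$$
*Then $\mathbb E\,S(p,ekg)\le R_n$.*

*Proof.* Draw $p_1,\dots,p_k$ independently from the prior. Give each of $n$ observations an independent uniform label $j\in\{1,\dots,k\}$, and draw it from $p_j$. Without the labels, this is an i.i.d. sample from $f=\frac1k\sum_jp_j$, which belongs to $\mathcal P$. So the Bayes risk for estimating $f$ is at most $R_n$, and revealing the labels can only lower it.

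Let $Y_j$ be the subsample with label $j$, and put $\hat p_j=\mathbb E[p_j\mid Y_j]$. Given the labelled sample, the posterior mean of $f$ is $\hat f=\frac1k\sum_j\hat p_j$. By Lemma 5(a) and symmetry,
$$R_n\ge\mathbb ES(f,e\hat f)=\frac1k\sum_j\mathbb E\int p_j\log_+\frac{\sum_ip_i}{e\sum_i\hat p_i}\ge\mathbb E\,S\Big(p_1,\ e\sum_i\hat p_i\Big).$$
Conditionally on the labels and on $(p_1,Y_1)$, each $\hat p_i$ with $i\ge2$ has mean $\bar p$. Jensen's inequality bounds the last expression below by
$$\mathbb E\,S\big(p_1,\ e(\hat p_1+(k-1)\bar p)\big).$$
Finally, $(p_1,Y_1)$ has the law of $(p,Y)$. ∎

A Hellinger ball can have a large KL radius. Lemma 8 implies that a sample from such a ball still carries little information.

**Lemma 9.** *Draw $p$ from a finite prior on $B(p_0,r)$, and let $X_1,X_2,\dots$ be i.i.d. from $p$. Put $\rho_j=\mathbb EK(p,\mathbb E[p\mid X_1,\dots,X_j])$. Then*
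$$\rho_j\lesssim R_n+r\log\frac{4n}{j+1}\qquad(0\le j\le n).\tag{2}$$
*For $Y$ as in Lemma 8, the mutual information satisfies*
$$I(p;Y)\lesssim\frac nk\big(R_n+r\log(ek)\big).\tag{3}$$

*Proof.* The density $g$ of Lemma 8 lies in $B(p_0,r)$, so $h^2(p,g)\le4r$. Lemmas 5(a) and 8 give
$$\mathbb E\rho_\tau\le\mathbb EK(p,g)\le R_n+32r\log(ek).$$
For $k=\lceil2n/(j+1)\rceil$, Markov's inequality gives $\mathbb P(\tau\le j)\ge1/2$. Since $\rho_j$ is nonincreasing, $\rho_j\le2\mathbb E\rho_\tau$. This proves (2).

By the chain rule, for $1\le m\le n$,
$$I(p;X_1,\dots,X_m)=\sum_{j<m}\rho_j\lesssim mR_n+rm\log(en/m).$$
The right side is concave in $m$ and vanishes at $m=0$. For any $k$, averaging over $m=\tau$ gives (3). ∎

## 4. The lower bound from confidence

**Proposition 10.** *$\omega(\ell/n)\lesssim R_{n,\delta}$.*

*Proof.* Suppose $P^n(K(p,\hat p)>r)\le\delta$ for every $p\in\mathcal P$. Fix $p_0\in\mathcal P$, and set
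$$G=\{K(p_0,\hat p)\le r\},\qquad q=\mathbb E_{P_0^n}[\hat p\mid G].$$
By convexity, $h^2(p_0,q)\le r$. We show that $K(p,q)\lesssim r$ for every $p\in B(p_0,\ell/(4n))$.

Put $p'=(p+p_0)/2\in\mathcal P$. Then
$$\int\frac{(p_0-p')^2}{p'}=\int\frac{(p-p_0)^2}{2(p+p_0)}\le h^2(p,p_0)\le\frac\ell{4n}.$$
By Cauchy–Schwarz and the guarantee at $p'$,
$$P_0^n\big(K(p',\hat p)>r\big)\le(\delta e^{\ell/4})^{1/2}=\delta^{3/8}<0.6 .$$
So $G'=G\cap\{K(p',\hat p)\le r\}$ has $P_0^n$-probability at least $1/7$. The density $q'=\mathbb E_{P_0^n}[\hat p\mid G']$ satisfies $q'\le7q$, $K(p',q')\le r$ and $K(p_0,q')\le r$. Hence
$$S(p,14eq)\le2S(p',eq')\le2r,\qquad h(p',p_0)\le2\sqrt r .$$
Convexity gives $h(p,p')\le h(p,p_0)/\sqrt2$, and therefore $h(p,p_0)\lesssim h(p',p_0)$. Thus $h^2(p,q)\lesssim r$, and Lemma 5(a) gives $K(p,q)\lesssim r$. Lemma 7(c) finishes the proof. ∎

Combining this with Lemma 7(a) and Markov's inequality gives
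$$\min(1/n,R_0)\lesssim\omega(1/n)\lesssim R_{n,1/4}\le4R_n.\tag{4}$$

## 5. The expected risk

### 5.1. Upper bound

By convexity, entropy at one scale controls all larger balls.

**Lemma 11.** *For $p\in\mathcal P$ and every integer $j\ge1$, $\ \log N(B(p,j^2\varepsilon),\varepsilon)\le2jD(\varepsilon)$.*

*Proof.* Join $p$ to $q\in\mathcal P$ by $p_s=p\cos^2s+q\sin^2s$, for $0\le s\le\pi/2$. Cauchy–Schwarz gives $(\sqrt p+\sqrt q)\sin s\cos s\le\sqrt{p_s}$. Hence $|\partial_s\sqrt{p_s}|\le|\sqrt p-\sqrt q|$. Every point of $B(p,j^2\varepsilon)$ can therefore be reached from $p$, within $\mathcal P$, in $2j$ steps of $h$-length at most $\sqrt\varepsilon$.

Let $A_i$ be the set reachable in $i$ such steps. Take a minimal cover of $A_i$ by KL balls of radius $\varepsilon$, and choose a point $u\in A_i$ in each ball. These balls have $h$-diameter at most $2\sqrt\varepsilon$, so the sets $B(u,9\varepsilon)$ cover $A_{i+1}$. Thus $N(A_{i+1},\varepsilon)\le e^{D(\varepsilon)}N(A_i,\varepsilon)$, and $A_0=\{p\}$. ∎

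**Proposition 12.** *For all $m\ge0$ and $n\ge1$, $\ R_m\le169\big(1+\frac n{m+1}\big)^2\varepsilon_n$.*

*Proof.* Let $D(\varepsilon)\le n\varepsilon$. By Lemma 11, $\mathcal P$ has a finite KL cover. Averaging its centres shows $R_0<\infty$. If $D(\varepsilon)=0$, the cover is a single ball and $R_0\le\varepsilon$. So assume $D(\varepsilon)\ge\log2$.

Fix a finite prior, and let $\tilde p\in\mathcal P$ be the posterior mean after $a$ observations. Condition on these observations. For each $j\ge1$, cover $B(\tilde p,j^2\varepsilon)$ as in Lemma 11, and spread weight $2^{-j}$ evenly over the centres. Each centre at level $j$ has weight at least $e^{-3jn\varepsilon}$.

The true density lies in a ball with $j\le1+h(p,\tilde p)/\sqrt\varepsilon$, and $\mathbb Eh(p,\tilde p)\le\sqrt{R_a}$. On $a$ further observations, the Bayes estimator does at least as well as (YB). By Lemma 6,
$$R_{2a}\le\varepsilon+\frac{3n\varepsilon}{a+1}\Big(1+\sqrt{R_a/\varepsilon}\Big)\qquad(a\ge0).$$

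Put $s_m=1+n/(m+1)$ and $y=\sup_mR_m/(\varepsilon s_m^2)$, which is finite. For $a=\lfloor m/2\rfloor$ we have $s_a\le2s_m$, so
$$R_m/\varepsilon\le1+6s_m(1+2s_m\sqrt y).$$
It follows that $y\le7+12\sqrt y$, and hence $y\le169$. Take the infimum over $\varepsilon$. ∎

### 5.2. Lower bound

A good estimator will give us a random KL cover. The next lemma turns it into a finite one.

**Lemma 13.** *Let $A$ be a set of densities, and let $\eta,\beta>0$. Suppose a random density $q$ satisfies $\mathbb P(K(p,q)\le\eta)\ge\beta$ for every $p\in A$. Then $N(A,C_1\eta)\le C\beta^{-5}$, for a universal $C_1\ge1$.*

*Proof.* If $h(p,p')>2\sqrt\eta$, the events $\{K(p,q)\le\eta\}$ and $\{K(p',q)\le\eta\}$ are disjoint. So $A$ is covered by at most $1/\beta$ sets of the form
$$A_u=\{p\in A:h(p,u)\le2\sqrt\eta\},\qquad u\in A.$$
It suffices to cover each $A_u$ by $C\beta^{-4}$ KL balls.

Replace $q$ by $u$ whenever $h(q,u)>3\sqrt\eta$. This preserves the hypothesis on $A_u$. Put $g=\mathbb Eq$ and $\kappa=e/\beta$. For $p\in A_u$ we have $\kappa g\ge e\,\mathbb E[q\mid K(p,q)\le\eta]$. Therefore
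$$S(p,\kappa g)\le\eta,\qquad h^2(p,g)+h^2(q,g)\lesssim\eta,\qquad K(p,g)\lesssim\eta\log\kappa .$$
Form $q^\sharp$ as in Lemma 5(b). Then $K(p,q^\sharp)\lesssim\eta$ with probability at least $\beta$.

We now linearize the loss in $L^2(g\,d\mu)$. Put
$$v=\log(q^\sharp/g),\qquad a_p=\min(p/g,\kappa^2)-1 .$$
Since $g/2\le q^\sharp\le\kappa g$ and $h^2(q^\sharp,g)\lesssim\eta$,
$$|v|\le\log\kappa,\qquad\|v\|^2\lesssim\eta,\qquad\Big|\int gv\Big|=K(g,q^\sharp)\lesssim\eta .$$
Also
$$\|a_p\|^2\le(1+\kappa)^2h^2(p,g)\lesssim\kappa^2\eta,\qquad(\log\kappa)\int(p-\kappa^2g)_+\le S(p,\kappa g)\le\eta .$$
Define $F_p(v)=K(p,g)-\langle a_p,v\rangle$. The decomposition $p=g+a_pg+(p-\kappa^2g)_+$ gives
$$|K(p,q^\sharp)-F_p(v)|\lesssim\eta.\tag{5}$$
In particular, $\mathbb P(F_p(v)\le C_0\eta)\ge\beta$ for a universal $C_0$.

Let $\phi$ equal $1$ below $C_0\eta$, equal $0$ above $(C_0+1)\eta$, and be linear in between. Take independent copies $v_1,\dots,v_m$ of $v$ and independent random signs $\sigma_i$. Symmetrization and the contraction inequality give
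$$\mathbb E\sup_{p\in A_u}\Big[\mathbb E\phi(F_p(v))-\frac1m\sum_i\phi(F_p(v_i))\Big]\le\frac2{\eta m}\,\mathbb E\sup_{p\in A_u}\sum_i\sigma_iF_p(v_i)\lesssim\frac\kappa{\sqrt m}.$$
The last step uses $\mathbb E|\sum\sigma_i|\le\sqrt m$ and $\mathbb E\|\sum\sigma_iv_i\|\lesssim\sqrt{m\eta}$.

For $m=\lceil C\beta^{-4}\rceil$ the bound is smaller than $\beta$. So, for some realization, every $p\in A_u$ has an index $i$ with $\phi(F_p(v_i))>0$. By (5), $K(p,q_i^\sharp)\lesssim\eta$. ∎

**Proof that $R_n\asymp\varepsilon_n$.** Proposition 12 gives $R_n\lesssim\varepsilon_n$. For the converse, assume $R_n<\infty$. Put $\eta=3R_n+1/n$ and $\varepsilon=C_1\eta$. Choose an estimator $\hat p$ whose maximal risk is at most $\eta/2$. Fix a ball $A=B(p_0,9\varepsilon)$.

By (3) with $k=1$, every finite prior on $A$ has $I(p;X_1,\dots,X_n)\lesssim n\varepsilon$. Apply Lemma 6 to the product densities on $\mathcal X^n$, with no observation. It gives a law $Q$ with $K(P^n,Q)\lesssim n\varepsilon$ for every $p\in A$.

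We change measure as in the generalized Fano method (see, for example, [4]). The event $E_p=\{K(p,\hat p)\le\eta\}$ has $P^n(E_p)\ge1/2$. By data processing,
$$\tfrac12\log\frac1{Q(E_p)}-\log2\le K(P^n,Q).$$
As $n\varepsilon\ge1$, this gives $Q(E_p)\ge e^{-Cn\varepsilon}$.

Apply Lemma 13 to $\hat p$, evaluated on a sample with law $Q$. We obtain $D(\varepsilon)\le C_2n\varepsilon$ for a universal integer $C_2$. Thus $\varepsilon_{C_2n}\lesssim R_n+1/n$. We also have $\varepsilon_m\le R_0$ for all $m$. By (4),
$$\varepsilon_{C_2n}\lesssim R_n.\tag{6}$$
Together with Proposition 12, this yields
$$R_m\lesssim\Big(1+\frac n{m+1}\Big)^2R_n\qquad(m\ge0,\ n\ge1).\tag{7}$$

Now take $m=\lfloor n/C_2\rfloor$. If $m\ge1$, then $\varepsilon_n\le\varepsilon_{C_2m}\lesssim R_m$ by (6). If $m=0$, then $\varepsilon_n\le R_0=R_m$. In both cases (7) gives $\varepsilon_n\lesssim R_n$. ∎

## 6. The minimax quantile

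### 6.1. Lower bound

By Proposition 10, it remains to prove $R_n\lesssim R_{n,1/4}$. Let $r>R_{n,1/4}$ be finite. By (4) and Lemma 7(c), $R_n\le R_0<\infty$. We may assume $R_n>0$.

Use $k+2$ independent samples of size $n$. On $k$ of them, run an estimator whose loss is at most $r$ with probability at least $3/4$. On another, run an estimator of risk at most $2R_n$. Combine the $k+1$ outputs by (YB) on the last sample. By independence,
$$R_{(k+2)n}\le r+2\cdot4^{-k}R_n+\frac{\log(k+1)}n .$$
By (7), $R_n\le C(k+3)^2R_{(k+2)n}$. A large universal $k$ therefore gives $R_n\lesssim r+1/n$. Since $R_n\le R_0$, inequality (4) gives $R_n\lesssim r$. ∎

### 6.2. Upper bound

Let $n\ge2$, put $t=\ell/n$, and assume $\varepsilon_n<\infty$. Choose $\varepsilon\le\varepsilon_n+t$ with $D(\varepsilon)\le n\varepsilon$. Put $r=C_3(\varepsilon+t)$, with $C_3$ a large universal constant. By Proposition 12 we may assume $r\ge\max(R_n,\varepsilon,t)$.

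**Step 1: Hellinger localization.** This step is the Le Cam–Birgé tournament. Let $\mathcal N\subset\mathcal P$ be a maximal set with pairwise $h$-distances greater than $2\sqrt\varepsilon$. A KL ball of radius $\varepsilon$ contains at most one of its points. By Lemma 11,
$$|\mathcal N\cap B(u,j^2\varepsilon)|\le e^{2jn\varepsilon}\qquad(u\in\mathcal P),$$
so $\mathcal N$ is finite.

For $u,v\in\mathcal N$ with $h(u,v)\ge8\sqrt\varepsilon$, test $B(u,4\varepsilon)$ against $B(v,4\varepsilon)$. By (Test), the errors are at most $e^{-nh^2(u,v)/8}$. The score of $u$ is its largest distance to a point that defeats it, or zero if there is none. Let $\tilde p$ have the smallest score.

Choose $u\in\mathcal N$ with $p\in B(u,4\varepsilon)$. Let $j$ be the least integer with $j\ge64$ and $j^2n\varepsilon\ge32\ell$. A union bound over dyadic shells shows that the score of $u$ exceeds $j\sqrt\varepsilon$ with probability at most
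$$\sum_{i\ge0}\exp\big(n\varepsilon(2^{i+2}j-4^ij^2/8)\big)\le\sum_{i\ge0}\exp(-4^ij^2n\varepsilon/16)\le\delta .$$
Otherwise $h(\tilde p,u)\le j\sqrt\varepsilon$, because in any tested pair one point defeats the other. So $p\in B(\tilde p,r)$ with probability at least $1-\delta$.

**Step 2: estimation within a ball.**

*Claim. For each $p_0\in\mathcal P$, there is an estimator using $n$ observations whose loss is at most $C(r+\omega(t))$ with probability at least $1-\delta$, for every $p\in B(p_0,r)$.*

Consider parameters $\theta=(p,E)$, where $p\in B(p_0,r)$ and $E\subset\mathcal X^n$ satisfies $P^n(E)\ge\delta$. Let $Z=(Z_1,\dots,Z_n)$ have law $Q_\theta=P^n(\cdot\mid E)$. It suffices to bound the Bayes risk of every finite prior on these parameters by $C(r+\omega(t))$. Indeed, Lemma 6 then gives one estimator whose conditional risk, given any event of probability at least $\delta$, is at most some $v\lesssim r+\omega(t)$. The event that its loss exceeds $v$ must then have probability less than $\delta$.

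Fix such a prior, and put $k=\lceil(r/t)^2\rceil$. For the analysis only, introduce a sample $Y$ from $p$ as in Lemma 8, independent of $Z$ given $\theta$. The associated density $g$ satisfies
$$h^2(p,g)\le4r,\qquad\mathbb ES(p,ekg)\le r,\qquad I(p;Y)\lesssim\frac{nr\log(ek)}k\lesssim\ell.\tag{8}$$
Here we used (3) and $r\le t\sqrt k$.

Write $Z^i=(Z_1,\dots,Z_i)$, and set
$$a_i=\mathbb E[p\mid Z^i],\qquad b_i=\mathbb E[p\mid Z^i,Y].$$
Both lie in $B(p_0,r)$. For every $i\le n$, the Bayes risk is at most
$$\mathbb EK(p,a_i)=\mathbb EK(p,b_i)+\mathbb EK(b_i,a_i).\tag{9}$$
The first term is the risk when $Y$ is available. The second is the cost of removing $Y$.

*The first term.* Let $i\ge\lfloor n/2\rfloor$. By Lemma 11, $B(p_0,r)$ has a KL $\varepsilon$-cover $q_1,\dots,q_m$ with $\log m\le4nr$. Form $q_j^\sharp$ as in Lemma 5(b), using $g$ and $\kappa=ek$. By (8),
$$\mathbb E\min_jK(p,q_j^\sharp)\lesssim r .$$
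The ratios between the $q_j^\sharp$ are at most $2ek$. Run (Agg) on them, using $Z^i$.

Conditionally on $(\theta,Y)$, the law of $Z$ is at most $e^\ell P^n$. So the bound in (Agg) fails with probability at most $e^{\ell-x}$. Integrating this tail, and using the optimality of $b_i$ given $(Z^i,Y)$, we obtain
$$\mathbb EK(p,b_i)\lesssim r+\frac{\log m+\ell\log(2ek)}n\lesssim r.\tag{10}$$

*The second term.* Let $p_i'$ be the conditional density of $Z_{i+1}$ given $(\theta,Z^i)$. Put $a_i'=\mathbb E[p_i'\mid Z^i]$ and $b_i'=\mathbb E[p_i'\mid Z^i,Y]$. As in Marton's proof of the blowing-up lemma [10], the chain rule gives
$$\sum_{i<n}\mathbb EK(p_i',p)=\mathbb EK(Q_\theta,P^n)\le\ell .$$
The chain rule, data processing and (8) also give
$$\sum_{i<n}\mathbb EK(b_i',a_i')=I(Y;Z)\le I(Y;p)\lesssim\ell .$$
By joint convexity, both $\mathbb Eh^2(a_i,a_i')$ and $\mathbb Eh^2(b_i,b_i')$ are at most $\mathbb Eh^2(p,p_i')$. The triangle inequality now yields $\sum_{i<n}\mathbb Eh^2(a_i,b_i)\lesssim\ell$. Hence some $i$ with $\lfloor n/2\rfloor\le i<n$ satisfies
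$$\mathbb Eh^2(a_i,b_i)\lesssim t .$$

For this $i$, the variable $L=\max\{1,h^2(a_i,b_i)/t\}$ satisfies $\mathbb EL\lesssim1$ and $L\le4r/t$. Conditionally on $Z^i$, the density $a_i$ is the mean of $b_i$. By (1), it does at least as well as the density given by Lemma 7(b) with centre $a_i$. Therefore
$$\mathbb EK(b_i,a_i)\lesssim\omega(t)+t\log(4er/t)\lesssim\omega(t)+r .$$
Together with (9) and (10), this proves the claim.

**Step 3: conclusion.** Run Step 1 on one sample and Step 2, with $p_0=\tilde p$, on a second. This gives
$$R_{2n,2\delta}\lesssim\varepsilon_n+t+\omega(t).$$
Every minimax quantile is at most $R_0$, so Lemma 7(a) absorbs the term $t$.

For a sample of size $n\ge4$, apply this bound with $\lfloor n/2\rfloor$ and $\delta/2$. Then $R_n\asymp\varepsilon_n$, inequality (7) and Lemma 7(c) give $R_{n,\delta}\lesssim\varepsilon_n+\omega(\ell/n)$. For $n\le3$, Proposition 12 gives $R_{n,\delta}\le R_0\lesssim\varepsilon_n$. This completes the proof of Theorem 1. ∎

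**Proof of Corollary 2.** Let $t=\ell/n$, $A=B(p_0,t)$ and $m=\lfloor1/t\rfloor\le n$. By Lemma 6 and (2), the minimax risk of the class $A$ satisfies
$$R_m(A)\lesssim R_n+t\log(4\ell).$$
If $m=0$, then $\operatorname{rad}(A)=R_m(A)$. If $m\ge1$, apply (4) to the convex class $A$. Since $1/m\ge t$, this gives $\operatorname{rad}(A)\lesssim R_m(A)$. Thus $\omega(t)\lesssim R_n+t\log(4\ell)$, and Theorem 1 finishes the proof. ∎

## 7. Misspecified mixtures: proof of Theorem 3

Let $\bar p=\frac1M\sum_jp_j$. If $K(p^\star,\bar p)=\infty$, every mixture has infinite risk and there is nothing to prove. Otherwise $\bar p(X)>0$ almost surely for $X\sim p^\star$. Put
$$\mathcal L(\theta)=\mathbb E\log\frac{\bar p(X)}{p_\theta(X)}=K(p^\star,p_\theta)-K(p^\star,\bar p),\qquad T=\lambda M+\ell .$$
We prove the bound with failure probability $3\delta$. Replacing $\delta$ by $\delta/3$ changes only the constant.

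Let $\tilde\theta$ minimize $n\mathcal L(\theta)-\lambda\sum_j\log\theta_j$. Both $\tilde\theta$ and $\hat\theta$ are unique and have positive coordinates. Define
$$z_j(\theta)=\theta_j/\tilde\theta_j,\qquad u_\theta=p_\theta/p_{\tilde\theta},\qquad\Lambda(\theta)=\sum_i\log u_\theta(X_i).$$
Differentiation under the expectation is allowed because $p_j/p_\theta\le1/\theta_j$. Stationarity at $\tilde\theta$ gives, for every $\theta\in\Delta$,
$$\lambda\sum_jz_j(\theta)-\lambda M=n\mathbb E(1-u_\theta)\le n\big(\mathcal L(\theta)-\mathcal L(\tilde\theta)\big).\tag{11}$$
In particular $\mathcal L(\tilde\theta)\le\min\mathcal L+\lambda M/n$. It remains to bound $\mathcal L(\hat\theta)-\mathcal L(\tilde\theta)$.

**Step 1: localization.** By (11),
$$\Psi(\theta):=n\mathbb E(\sqrt{u_\theta}-1)^2+\lambda\sum_jz_j(\theta)=2n\mathbb E(1-\sqrt{u_\theta})+\lambda M .$$
The function $\Psi$ is continuous and convex, and $\Psi(\tilde\theta)=\lambda M$. So $V=\{\theta\in\Delta:\Psi(\theta)\le500T\}$ is convex and has positive $(M-1)$-dimensional volume.

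Let $\nu$ be the uniform law on $V$. Let $\theta'$ be uniform on $(V+\tilde\theta)/2\subset V$, and write $\mathbb E'$ for expectation over $\theta'$ alone.

For each fixed $\theta$,
$$\mathbb Ee^{\Lambda(\theta)/2}=(\mathbb E\sqrt{u_\theta})^n\le e^{(\lambda M-\Psi(\theta))/2}.$$
Also $u_{\theta'}\ge1/2$, and $1/u-1\le1-u+6(\sqrt u-1)^2$ for $u\ge1/2$. With (11), this gives
$$\mathbb Ee^{-\Lambda(\theta')}\le e^{6\Psi(\theta')}\le e^{3000T}.$$
By Jensen's and Markov's inequalities, with probability at least $1-2\delta$,
$$\int e^{(\Lambda+\Psi)/2}d\nu\le e^{3T/2},\qquad\mathbb E'\Lambda(\theta')\ge-3001T.\tag{12}$$
We work on this event.

To pass from these averages to a uniform bound, we use a homothety, as in the volumetric arguments of [5]. Fix any $\theta\in V$, and put $\xi=0.98\,\theta+0.02\,\theta'$. Then $\xi$ is uniform on a subset of $V$ of $\nu$-measure $100^{-(M-1)}$. Jensen's inequality and (12) give
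$$\mathbb E'[\Lambda(\xi)+\Psi(\xi)]\le3T+2M\log100\le13T .$$
Concavity of $\Lambda$ gives $\mathbb E'\Lambda(\xi)\ge0.98\Lambda(\theta)-61T$. By convexity,
$$n\mathbb E(\sqrt{u_\xi}-\sqrt{u_\theta})^2\le0.02\,n\mathbb E(\sqrt{u_{\theta'}}-\sqrt{u_\theta})^2\le40T .$$
Since also $\theta\le2\xi$ coordinatewise, we get $\Psi(\theta)\le2\Psi(\xi)+80T$. Combining these bounds,
$$0.98\,\Lambda(\theta)+\tfrac12\Psi(\theta)\le125T\qquad\text{for all }\theta\in V.\tag{13}$$

If $\Psi(\theta)=500T$, then (13) gives $\Lambda(\theta)\le-125T$, whereas
$$\lambda\sum_j\log z_j(\theta)\le\lambda M\log\frac{500T}{\lambda M}\le T\log500 .$$
So the empirical objective is strictly smaller at such a point than at $\tilde\theta$. By concavity, no such point lies on the segment from $\tilde\theta$ to $\hat\theta$. Therefore $\hat\theta\in V$, and (13) gives $\Lambda(\hat\theta)\le128T$.

**Step 2: the empirical first-order condition.** Write $u=u_{\hat\theta}$ and $z_j=z_j(\hat\theta)$. The derivative of the empirical objective at $\hat\theta$ in the direction $\tilde\theta-\hat\theta$ vanishes. Equivalently,
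$$\sum_i\Big(\frac1{u(X_i)}-1+\log u(X_i)\Big)+\lambda\sum_j\frac1{z_j}=\lambda M+\Lambda(\hat\theta)\le129T .$$
All terms on the left are nonnegative. Moreover, $1/y-1+\log y\ge\kappa/7$ whenever $y\le1/\kappa$ and $\kappa\ge2$. Put $W=629T/\lambda$. Since $\hat\theta\in V$, we obtain
$$\sum_j\Big(z_j+\frac1{z_j}\Big)\le W,\qquad\#\{i:u(X_i)\le1/\kappa\}\lesssim\frac T\kappa\quad(\kappa\ge2).\tag{14}$$
In particular, $u\ge\min_jz_j\ge1/W$.

**Step 3: the lower tail of $u$.** The sets on which $u$ is small can be bracketed by families whose entropy decays geometrically with the level.

For an integer $a\ge1$, put $\kappa=2^a$ and $\mathcal M_a=\{m\in\mathbb Z^M:\|m\|_1\le W/\kappa\}$. Then
$$|\mathcal M_a|\le\kappa^{W/\kappa}\sum_{m\in\mathbb Z^M}\kappa^{-\|m\|_1}=\kappa^{W/\kappa}\Big(\frac{\kappa+1}{\kappa-1}\Big)^M,$$
so $\log|\mathcal M_a|\lesssim Ta2^{-a}$. For $m\in\mathcal M_a$, define the nonrandom set
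$$A_{a,m}=\Big\{x:\sum_j\kappa^{m_j}\tilde\theta_jp_j(x)\le\kappa^{-2}p_{\tilde\theta}(x)\Big\}.$$
For any set $A$, the count $n_A=\#\{i:X_i\in A\}$ satisfies $\mathbb Ee^{-n_A}\le e^{-nP^\star(A)/2}$. By a union bound, with probability at least $1-\delta$,
$$nP^\star(A_{a,m})\le2\big(n_{A_{a,m}}+\log|\mathcal M_a|+a+\ell\big)\qquad\text{for all }a\ge1,\ m\in\mathcal M_a.\tag{15}$$

Given $a$, obtain $m_j$ by rounding $\log_\kappa z_j$ toward zero. Then $\kappa|m_j|\le\kappa^{|m_j|}\le\max(z_j,1/z_j)$, so $m\in\mathcal M_a$ by (14). Since $\kappa^{m_j}$ is within a factor $\kappa$ of $z_j$, we have, up to a $P^\star$-null set,
$$\{u\le\kappa^{-3}\}\subset A_{a,m}\subset\{u\le\kappa^{-1}\}.$$
Thus (14) and (15) give
$$nP^\star(u\le8^{-a})\lesssim Ta2^{-a}+a+\ell .$$
The left side is zero when $a>\log_8W$.

For every $y>0$,
$$-\log y\le1-y+C(\sqrt y-1)^2+(\log8)\sum_{a\ge1}\mathbf 1\{y\le8^{-a}\}.$$
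Put $y=u(X)$ and take expectations over $X$. Using (11) and $\Psi(\hat\theta)\le500T$,
$$n\big(\mathcal L(\hat\theta)-\mathcal L(\tilde\theta)\big)\lesssim T+\log^2W+\ell\log W\lesssim\lambda M+\ell\log(M+\ell/\lambda).\tag{16}$$
This proves the high-probability bound. For $\lambda=1$, integrating the tail gives the bound in expectation. ∎

The bound on $\mathcal L$ did not use $\int p_j=1$. It therefore also applies to log-optimal portfolio selection from i.i.d. nonnegative, nonzero return vectors.

We need one more consequence of the proof.

**Lemma 14.** *Let $\lambda=1+\ell/M$. On the event above, every $\theta\in\Delta$ with $\mathcal L(\theta)\le\mathcal L(\hat\theta)$ satisfies $\theta\le C_4M^3\hat\theta$ coordinatewise, for a universal $C_4\ge1$.*

*Proof.* By (11) and (16), $\sum_j\theta_j/\tilde\theta_j\lesssim M\log M$. By (14), $\tilde\theta_j\le W\hat\theta_j$, and now $W\lesssim M$. ∎

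## 8. Misspecified aggregation: proof of Theorem 4

We may again assume $K(p^\star,\bar p)<\infty$. If $n\le2$, output $\bar p$, whose excess risk is at most $\log M$. Otherwise use three independent blocks of size $\lfloor n/3\rfloor$.

*Block 1.* For each nonempty $J\subset\{1,\dots,M\}$, let $\hat\theta^J\in\Delta$ be the estimator of Theorem 3 for the subdictionary $J$, with $\lambda=1+\ell/|J|$. If $J$ is a singleton, take the corresponding vertex. If the objective is identically $-\infty$, take uniform weights on $J$. Write $\hat\theta$ for the estimator on the full dictionary, and define
$$\zeta^J=\begin{cases}(1-\frac1M)\hat\theta^J+\frac1M\hat\theta&\text{if }\hat\theta^J\le C_4M^3\hat\theta,\\[2pt]\hat\theta&\text{otherwise.}\end{cases}$$
Every $\zeta^J$ lies between $\hat\theta/M$ and $C_4M^3\hat\theta$. So the densities $p_{\zeta^J}$, and all their mixtures, have pairwise ratios at most $C_4M^4$.

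*Block 2.* For each $s=1,\dots,M$, apply (Agg) to $\{p_{\zeta^J}:|J|=s\}$.

*Block 3.* Apply (Agg) to the resulting $M$ densities, and output the result $\hat p$.

For the analysis, work on the event of Theorem 3 and Lemma 14 for the full dictionary. We claim that, for every $J$,
$$\mathcal L(\zeta^J)\le\mathcal L(\hat\theta^J)+C\ell/n.\tag{17}$$
If $\mathcal L(\hat\theta^J)>\mathcal L(\hat\theta)$, convexity gives $\mathcal L(\zeta^J)\le\mathcal L(\hat\theta^J)$ in both cases of the definition. Otherwise Lemma 14 puts us in the first case, and
$$\mathcal L(\zeta^J)-\mathcal L(\hat\theta^J)\le\frac{\mathcal L(\hat\theta)-\min\mathcal L}M\lesssim\frac{M+\ell\log M}{Mn}\lesssim\frac\ell n .$$
This proves (17).

Now fix a nonrandom $\theta$ of finite risk, with support $J$ and $|J|=s$. Theorem 3 for this subdictionary gives
$$\mathcal L(\hat\theta^J)\le\mathcal L(\theta)+C(s+\ell\log M)/n$$
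with probability at least $1-\delta$; for $s=1$ this is trivial. Combine it with (17) and the two applications of (Agg), each with $x=\ell$. Since $\log\binom Ms\le s\log(eM/s)$, with probability at least $1-6\delta$,
$$K(p^\star,\hat p)\le K(p^\star,p_\theta)+C\,\frac{s\log(eM/s)+\ell\log M}n .$$
Run the construction with $\delta/6$ in place of $\delta$. The right side of the resulting bound is nonrandom and lower semicontinuous in $\theta$. Taking $\theta$ to be its minimizer proves the theorem. ∎

For model aggregation alone, only $\hat\theta$ and the singletons are needed. The procedure then consists of one concave maximization and one run of (Agg) on $M$ densities.
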